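\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\bB}{\mathbb B}
\newcommand{\bA}{\mathbf A}
\DeclareMathOperator{\Div}{Div}
\DeclareMathOperator{\rank}{rank}

\begin{document}

\title[Multi-parameter maximal averages over curves]
{Sharp maximal estimates for\\ multi-parameter families of curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the exact range of $L^p$ boundedness of the maximal average over an
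$m$-parameter family of nondegenerate curves in $\R^d$ which have a common tangent
indicatrix and satisfy a cinematic curvature condition. For all $d\ge2$ and $m\ge1$,
with or without translation invariance, the operator is bounded if and only if
$p>1+m(d-1)$. The case $m=1$ contains the helical maximal theorem, and the case
$d=2$ gives the optimal range for the multi-parameter cinematic maximal functions in
the plane. The proof uses the Kakeya maximal theorem and the restricted projection
theorem for polynomials, and passes to smooth families by an induction on intervals.
\end{abstract}

\maketitle

\section{Introduction}

The behavior of a maximal average over curves depends on two integers: the dimension
of the ambient space and the number of parameters in the supremum. Much is known when
one of them is as small as possible. In this paper both are arbitrary.

Let $I$ be an interval and let $\gamma:I\to\R^d$ be a smooth curve which is
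nondegenerate:
\begin{equation}\label{nondeg}
\det\big(\gamma'(s),\dots,\gamma^{(d)}(s)\big)\ne0,\qquad s\in I.
\end{equation}
The basic one-parameter operator is the helical maximal function
\[
M_\gamma f(x)=\sup_{t>0}\Big|\int f(x-t\gamma(s))\psi(s)\,ds\Big|.
\]
Bourgain \cite{B} proved that it is bounded on $L^p(\R^2)$ for $p>2$. In $\R^3$,
Pramanik and Seeger \cite{PS} obtained bounds for large $p$, and the range $p>3$ was
reached in \cite{KLO1,BGHS}. Ko, Lee, and Oh \cite{KLO2} proved boundedness in every
dimension for $p>2(d-1)$ and conjectured the range $p>d$. These bounds rest on local
smoothing estimates. The optimal ones, due to Gan, Maldague, and Oh \cite{GMO}, give
the conjectured range only for $d\le4$ (see also \cite{BH}). After further progress
by Oh and Woo \cite{OW}, the conjecture was recently proved by Gan, Oh, and Shin
\cite{GOS}.

Suprema over $m\ge2$ parameters have mostly been studied in the plane
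\cite{LLO,Z,CCGSYZ}. Under a cinematic curvature condition, Chang, Chen, Guo, Shen,
Yang, and Zahl \cite{CCGSYZ} proved boundedness for $p>m+2$. Zahl's examples
\cite{Z} rule out $p<m+1$, and the determination of the optimal range is Problem 1
in \cite{CCGSYZ}. For $d\ge3$ there is an estimate for a two-parameter family of
helices in \cite{PS}, but we know of no sharp result in the literature.

\subsubsection*{Maximal estimate}
The dilates $t\gamma$ all point in the same direction at a given value of $s$. We
keep this property and let everything else vary. Let $\Omega\subset\R^d\times\R^l$ be
open, write $z=(x,t)$, and let $\Gamma:\Omega\times I\to\R^d$ be a smooth map with
\begin{equation}\label{parallel}
\partial_s\Gamma(z,s)=a(z,s)\,\gamma'(s),\qquad a(z,s)\neq0.
\end{equation}
Thus the dilation factor may change along the curve. In the plane this is, locally,
no restriction on a family of curves with nonzero curvature. In $\R^3$, with
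$\gamma'=(\cos s,\sin s,1)$, it describes the nondegenerate curves tangent to the
light cone. We say that $\Gamma$ satisfies the cinematic condition of order
$m\ge l$ if
\begin{equation}\label{cin}\tag*{$\mathfrak C(m)$}
\rank\,\partial_z\big(\Gamma,\,a,\,\partial_sa,\dots,\partial_s^{m-1}a\big)=d+l
\quad\text{on }\Omega\times I.
\end{equation}
For a smooth $\psi$ compactly supported in the interior of $\Omega\times I$, set
\[
\cA f(z)=\int f(\Gamma(z,s))\psi(z,s)\,ds,\qquad \cM f(x)=\sup_t|\cA f(x,t)|,
\]
and denote
\[
p_0=1+m(d-1).
\]

\begin{thm}\label{main}
Let $d\ge2$ and $1\le l\le m$. Suppose \eqref{nondeg}, \eqref{parallel}, and
\ref{cin} hold. Then, for $p>p_0$ and continuous $f$,
\begin{equation}\label{Mf}
\|\cM f\|_{L^p(\R^d)}\le C\|f\|_{L^p(\R^d)}.
\end{equation}
If $l=m$, $\psi\ge0$, and $\psi\not\equiv0$, then \eqref{Mf} fails for
$1\le p\le p_0$.
\end{thm}

When $d=2$ and $l=m$, \ref{cin} is the condition of \cite{CCGSYZ} written in the
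Legendre dual variables. Nonzero curvature can be arranged locally by the map
$(y_1,y_2)\mapsto(y_1,y_2+Cy_1^2)$. So the answer to their problem is $p>m+1$.
For translation invariant families we may also take the supremum over all scales.

\begin{cor}\label{global}
Let $\gamma_t$, with $t$ in an open subset of $\R^m$, be a smooth family of curves
such that $\gamma_t'(s)=a(t,s)\gamma'(s)$, $a\ne0$, and
$\det(\partial_{t_i}\partial_s^{j-1}a)_{i,j=1}^m\neq0$. Let $\psi\ge0$ be a nonzero
smooth cutoff. Then
\[
f\mapsto\sup_{j\in\mathbb Z}\,\sup_t\Big|\int f(x-2^j\gamma_t(s))\psi(t,s)\,ds\Big|
\]
is bounded on $L^p(\R^d)$, $p\ge1$, if and only if $p>p_0$.
\end{cor}

The choice $\gamma_t=t\gamma$ recovers the theorem of \cite{GOS}. For an example with
any $d$ and $m$, take the supremum of the averages over the curves
$x-\int_0^sa(r)\gamma'(r)\,dr$, where $a$ runs over all positive polynomials of
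degree less than $m$ with $\max_Ia\le2\min_Ia$.

We stress that \eqref{parallel} is essential to our argument. We do not treat
families whose directions depend on $t$, such as $(t_1s,t_2s^2,\dots,t_ds^d)$ with
$d\ge3$.

\subsubsection*{Smoothing estimate}
We deduce \eqref{Mf} from a smoothing estimate which holds for every measure $\mu$ on
$\Omega$ such that
\begin{equation}\label{frost}
\mu(\{z':|z'-z|\le r\})\le r^d\qquad\text{for all }z\text{ and }r>0.
\end{equation}
Let $\Delta_k$ be a Littlewood--Paley projection to frequencies of size about $2^k$.

\begin{thm}\label{decay}
Suppose \eqref{nondeg}, \eqref{parallel}, and \ref{cin} hold, and let
$p_0<p<\infty$. There are $\sigma>0$ and $C$ such that, whenever \eqref{frost}
holds,
\[
\|\cA\Delta_kf\|_{L^p(\mu)}\le C2^{-\sigma k}\|f\|_{L^p(\R^d)},\qquad k\ge1.
\]
\end{thm}

\subsubsection*{Packing of curves}
Apply \eqref{Mf} to continuous functions increasing to the indicator function of an
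open set of small measure. This shows that such families have no Nikodym sets.

\begin{cor}
Suppose \eqref{nondeg}, \eqref{parallel}, and \ref{cin} hold, and let
$F\subset\R^d$ have measure zero. Then, for almost every $x$, the set
$\{s:\Gamma(x,t,s)\in F\}$ has measure zero for every $t$ with $(x,t)\in\Omega$.
\end{cor}

\subsubsection*{Our approach}
A curve satisfying \eqref{parallel} is determined by one scalar function, the support
function of its osculating hyperplanes. We work with the jets of these functions and
do not use Sobolev embedding in $t$.

\noindent$\bullet$
Curves which cross at $d$ separated values of $s$ are transversal. A broad--narrow
decomposition in the manner of Bourgain and Guth \cite{BG} therefore reduces the
problem to an estimate for the jets, Theorem \ref{jets}. Such a decomposition was
applied to $M_\gamma$ in \cite{OW}. For the broad part we use an inequality of Serre
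\cite{Se}; its relevance to curved multilinear Kakeya estimates was observed by He and
Jian \cite{HJ2}. For jets of order zero, Theorem \ref{jets} with $\alpha=1$ is
essentially due to Zahl \cite{Z}, who extended Wolff's theorem on circles \cite{W}.

\noindent$\bullet$
For polynomials we derive the jet estimate from two known results: the projection
theorem of Gan, Guo, and Wang \cite{GGW}, and the Kakeya maximal theorem in all
dimensions, from the recent manuscript \cite{OA}. Both are stated in Section
\ref{sec:poly}. We use Nadjimzadah's lifting of polynomial curves to lines
\cite{Na,HJ1}. In suitable coordinates the lifting gives the exact exponent.

\noindent$\bullet$
The main step is the passage from polynomials to smooth families. Polynomial
approximation is accurate only over a short range of scales, and multiplying the
estimates for successive ranges would ruin the exponent. Instead we show that a
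Frostman condition is inherited, on average, by subintervals (Proposition
\ref{onestep}). Different ranges of scales then enter through a supremum and not
through a product. The argument is related to the iteration in \cite{PS} and to the
way projection theorems are used by Lindenstrauss and Mohammadi \cite{LM}.

\smallskip
\noindent\emph{Organization of the paper.}
In Section \ref{sec:red} we prove the positive results assuming Theorem \ref{jets},
and then show that the range of $p$ is sharp. Section \ref{sec:jets} reduces Theorem
\ref{jets} to the polynomial case, which is treated in Section \ref{sec:poly}.

\section{Reduction to an estimate for jets}\label{sec:red}

\noindent{\bf Notation.}
We use the maximum norm on Euclidean spaces and write $\|\mu\|$ for the mass of a
measure. Throughout, $0<\delta\le1/2$ and $\epsilon>0$ is arbitrary. Implicit
constants may depend on $\epsilon$ and on the fixed data, but not on $\delta$, the
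measures, or the functions being estimated. A box is a rectangle centered at the
origin with sides parallel to the axes.

\medskip
For a finite measure $\nu$ on $\R^n$, a box $\cB$, and $1<q\le2$, set
\[
\cE_q(\nu,\cB)=\int\Big(\frac{\nu(y+\cB)}{|\cB|}\Big)^qdy,\qquad
\cE_q(\nu,\delta)=\cE_q(\nu,[-\delta,\delta]^n).
\]
By Minkowski's inequality $\cE_q^{1/q}$ is subadditive in $\nu$, and it does not
increase when $\nu$ is convolved with a probability measure. Moreover,
\begin{align}
\cE_q(\nu,\cB)&\sim\int\Big(\frac{\nu(y+\cB)}{|\cB|}\Big)^{q-1}d\nu(y),\label{E1}\\
\cE_q(\nu,\cB)&\lesssim\cE_q(\nu,\cB')\qquad\text{if }\cB'\subset C\cB.\label{E2}
\end{align}
Indeed, both sides of \eqref{E1} are comparable to $|\cB|^{1-q}\sum_T\nu(T)^q$, where
$T$ runs over a tiling by translates of $\cB$. For \eqref{E2} use
$\chi_\cB\le|\cB'|^{-1}\chi_{\cB'}*\chi_{(C+1)\cB}$. It follows that
$\cE_q(\nu,\delta)$ changes by a bounded factor if the mass of $\nu$ is moved by
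$O(\delta)$, or if we apply a linear map with bounded norm and bounded inverse.

\begin{defn}
Let $I$ be a compact interval and $B\ge1$. For $h\in C^N(I)$ and $n\le N$, put
\[
\pi_s^nh=\big(h(s),h'(s),\dots,h^{(n-1)}(s)\big),\qquad\|h\|=\sup_{s\in I}|\pi_s^Nh|.
\]
We say $\cF\subset C^N(I)$ is of type $(N,B)$ if every $h\in\cF-\cF$ satisfies
$\|h\|\le B$ and $|h^{(N)}(s)|\le B|\pi_s^Nh|$ for $s\in I$. We denote by $\bB(P,r)$
the closed balls in $(\cF,\|\cdot\|)$, and by $\pi^n_s\mu$ the image under $\pi_s^n$
of a measure $\mu$ on $\cF$.
\end{defn}

By Gronwall's inequality,
\begin{equation}\label{gron}
\|h\|\sim|\pi_s^Nh|,\qquad h\in\cF-\cF,\ s\in I.
\end{equation}

\begin{thm}\label{jets}
Let $\cF$ be of type $(N,B)$. Let $n\ge1$, $\alpha\in\{n,n+1\}$, $\alpha<N$, and
\[
q=1+\frac1{n(N-\alpha)}.
\]
Suppose $\mu$ is a Borel measure on $\cF$ with $\mu(\bB(P,r))\le Ar^\alpha$ for
$P\in\cF$ and $r\ge\delta^n$. Then, with $C=C(\epsilon,N,B,|I|)$,
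\[
\int_I\cE_q(\pi_s^n\mu,\delta)\,ds\le C\delta^{-\epsilon}A^{q-1}\|\mu\|.
\]
\end{thm}

\subsection{Support functions}
Set $v=\gamma'$ and $N=d+m$. Define $\xi(s)\in\R^d$ by $\xi\cdot v^{(j)}=0$ for
$j\le d-2$ and $\xi\cdot v^{(d-1)}=1$. Repeated differentiation gives
\begin{equation}\label{dual}
\xi^{(i)}\cdot v^{(j)}=\begin{cases}0,&i+j\le d-2,\\(-1)^i,&i+j=d-1.\end{cases}
\end{equation}
In particular, $\xi,\dots,\xi^{(d-1)}$ are linearly independent. Let
$P_z(s)=\xi(s)\cdot\Gamma(z,s)$. From \eqref{parallel} and \eqref{dual} we get
\begin{equation}\label{Pj}
P_z^{(j)}(s)=\xi^{(j)}(s)\cdot\Gamma(z,s),\qquad 0\le j\le d-1.
\end{equation}
For $i\ge0$, $P_z^{(d+i)}$ is the sum of $\xi^{(d+i)}\cdot\Gamma$,
$(-1)^{d-1}\partial_s^ia$, and a combination of $a,\dots,\partial_s^{i-1}a$ with
coefficients depending only on $s$. Thus \ref{cin} says that $z\mapsto\pi_s^NP_z$ is
an immersion.

By a partition of unity we may assume that $I$ is a short compact interval, that
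$\psi$ is supported in the interior of $U\times I$ for a small closed ball
$U\subset\Omega$, and that $|\pi_s^N(P_z-P_{z'})|\sim|z-z'|$ for $z,z'\in U$ and
$s\in I$. Then $\cF=\{P_z:z\in U\}$ is of type $(N,B)$ for some $B$. We identify $z$
with $P_z$.

Let $p_1=1+md$, and let $q_0,q_1$ be the conjugate exponents of $p_0,p_1$. If $\mu$ is
a measure on $U$ satisfying \eqref{frost}, Theorem \ref{jets} with $\alpha=d$ and
$n=d-1,d$ gives
\begin{align}
\int_I\cE_{q_0}(\pi_s^{d-1}\mu,\delta)\,ds&\lesssim\delta^{-\epsilon}\|\mu\|,\label{J0}\\
\int_I\cE_{q_1}(\pi_s^{d}\mu,\delta)\,ds&\lesssim\delta^{-\epsilon}\|\mu\|.\label{J1}
\end{align}
From these we derive the following.

\begin{prop}\label{two}
There is $c>0$ such that, for $k\ge1$ and $\mu$ satisfying \eqref{frost},
\begin{align}
\|\cA\Delta_kf\|_{L^{p_0,\infty}(\mu)}&\lesssim2^{\epsilon k}\|f\|_{p_0},\label{crit}\\
\|\cA\Delta_kf\|_{L^{p_1,\infty}(\mu)}&\lesssim2^{-ck}\|f\|_{p_1}.\label{gain}
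\end{align}
\end{prop}

Theorem \ref{decay} follows by interpolating \eqref{crit}, \eqref{gain}, and the
trivial $L^\infty$ bound. The low frequency part of $f$ is bounded by $C\|f\|_p$, so
summation gives $\|\cA f\|_{L^p(\mu)}\lesssim\|f\|_p$ for $p>p_0$. For any Borel
function $t(x)$, the image of $2^{-d}dx$ under $x\mapsto(x,t(x))$ satisfies
\eqref{frost}. This proves \eqref{Mf}.

For Corollary \ref{global}, note that $\Gamma=x-\gamma_t(s)$ satisfies \ref{cin}. Let
$\cM_j$ be the supremum over $t$ for a fixed $j$. Theorem \ref{decay} bounds
$\cM_0\Delta_kf$ on each unit cube. Since the kernel of $\Delta_k$ decays rapidly, we
may sum over the cubes and rescale to get, for some $\sigma>0$,
$\|\cM_j\Delta_{k-j}f\|_p\lesssim2^{-\sigma k}\|\widetilde\Delta_{k-j}f\|_p$. Here
$\widetilde\Delta_j$ is a slightly wider projection. Now
\[
\sup_j\cM_jf\lesssim M_{\rm HL}f+\sum_{k\ge1}\Big(\sum_j|\cM_j\Delta_{k-j}f|^p\Big)^{1/p},
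\]
where $M_{\rm HL}$ is the Hardy--Littlewood maximal operator, and
$\sum_j\|\widetilde\Delta_jf\|_p^p\lesssim\|f\|_p^p$ because $p>p_0\ge2$. This gives
boundedness. The converse follows from Section \ref{sec:sharp}.

We make two reductions for the proof of Proposition \ref{two}. Restrictions of $\mu$
also satisfy \eqref{frost}. So a weak $L^p$ bound follows once we bound
$\int|\cA\Delta_kf|\,d\mu$ by the same quantity times $\|\mu\|^{1/p'}$. Next, let
$\delta=2^{-k}$ and $\phi_\delta=(2\delta)^{-d}\chi_{[-\delta,\delta]^d}$. If
$\widehat h$ is supported in $\{|\eta|\lesssim2^k\}$, then
\begin{equation}\label{band}
|h|\lesssim\phi_\delta*\Phi_\delta*|h|,\qquad
\Phi_\delta(y)=\delta^{-d}(1+|y|/\delta)^{-d-1}.
\end{equation}

\subsection{Proof of \eqref{gain}}
Let $\ell=\delta^{2/3}$ and $p=p_1$. Take $\beta\in C_c^\infty((-2,2))$ equal to $1$
on $[-1,1]$, and put $\beta_1(\tau)=(1-\beta(\tau))/(i\tau)$. With $D=-i\nabla$, set
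\[
u_s=\beta(\ell v(s)\cdot D)\Delta_kf,\qquad w_s=\beta_1(\ell v(s)\cdot D)\Delta_kf.
\]
Then $\Delta_kf=u_s+\ell v(s)\cdot\nabla w_s$. By \eqref{parallel},
\[
a\,v(s)\cdot\nabla w_s(\Gamma)=\tfrac d{ds}\big[w_s(\Gamma)\big]-(\partial_sw_s)(\Gamma).
\]
Integrating by parts in $s$, we obtain
\[
|\cA\Delta_kf(z)|\lesssim\int_IH_s(\Gamma(z,s))\,ds,\qquad
H_s=|u_s|+\ell|w_s|+\ell|\partial_sw_s|.
\]
The functions $\beta,\beta_1,\beta_1'$ belong to $H^1(\R)$, so their Fourier
transforms are integrable. Hence $\|u_s\|_\infty\lesssim\|f\|_\infty$ and
\[
\ell\|w_s\|_p+\ell\|\partial_sw_s\|_p\lesssim(\ell+\ell^2/\delta)\|f\|_p
\lesssim\delta^{1/3}\|f\|_p.
\]
If $|\eta|\sim1/\delta$, then \eqref{nondeg} and the usual sublevel set estimate show
that $\{s:|v(s)\cdot\eta|\le2/\ell\}$ has measure $O((\delta/\ell)^{1/(d-1)})$.
Plancherel's theorem and interpolation with the $L^\infty$ bound give
$\int_I\|u_s\|_p^p\,ds\lesssim\delta^{1/(3d-3)}\|f\|_p^p$. Altogether,
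$(\int_I\|H_s\|_p^p\,ds)^{1/p}\lesssim\delta^{2c}\|f\|_p$ for some $c>0$.

By \eqref{Pj}, $\Gamma(z,s)$ and $\pi_s^dP_z$ differ by an invertible linear map. So
\eqref{band}, H\"older's inequality, and \eqref{J1} yield
\[
\int|\cA\Delta_kf|\,d\mu\lesssim\Big(\int_I\|H_s\|_p^p\,ds\Big)^{\frac1p}
\Big(\int_I\cE_{q_1}(\pi_s^d\mu,\delta)\,ds\Big)^{\frac1{q_1}}
\lesssim\delta^c\|f\|_p\|\mu\|^{\frac1{q_1}}.\qed
\]

\subsection{Proof of \eqref{crit}}
Let $q=q_0$ and note that $q\le d/(d-1)$. For an interval $J\subset I$, set
\[
F_J(y)=\int_J\int\phi_\delta(y-\Gamma(z,s))\,d\mu(z)\,ds.
\]
By \eqref{band} and H\"older's inequality, it suffices to prove
\begin{equation}\label{FI}
\|F_I\|_q^q\lesssim\delta^{-3\epsilon}\|\mu\|.
\end{equation}

Fix an integer $K$ with $K^\epsilon\ge(4d)^2$. The children of $J$ are the $K$
intervals $J'$ obtained by dividing it equally. Let $G_J$ be the set of $y$ such that
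$F_{J'}(y)\ge F_J(y)/2K$ for at least $2d$ children. The children which fail this
inequality contribute at most $F_J(y)/2$. Thus $F_J\le4d\max_{J'}F_{J'}$ off $G_J$,
and
\begin{equation}\label{BN}
\|F_J\|_q^q\le\int_{G_J}F_J^q+(4d)^2\sum_{J'}\|F_{J'}\|_q^q.
\end{equation}

\begin{lem}\label{broad}
If $\ell=|J|$ is sufficiently small in terms of $K$, then
\[
\int_{G_J}F_J^q\lesssim\int_J\cE_q(\pi_s^{d-1}\mu,\ell^d)\,ds.
\]
\end{lem}

Assuming the lemma, we prove \eqref{FI}. Divide $I$ into $O(1)$ equal intervals to
which the lemma applies, and iterate \eqref{BN} until the length is at most $\delta$.
This takes at most $1+\log_K(1/\delta)$ steps, so the powers of $4d$ amount to
$O(\delta^{-\epsilon})$.

If $|J|=\ell\le\delta$, then for every $s\in J$ we have
$F_J(y)\lesssim\ell\delta^{-d}\mu\{z:|\Gamma(z,s)-y|\le C\delta\}$. By \eqref{Pj},
$|\Gamma(z,s)-\Gamma(z',s)|\lesssim\delta$ implies
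$|\pi_s^{d-1}(P_z-P_{z'})|\lesssim\delta$. So \eqref{E1} gives
\[
\|F_J\|_q^q\lesssim\ell^q\delta^{1-q}\cE_q(\pi_s^{d-1}\mu,\delta)
\le\ell\,\cE_q(\pi_s^{d-1}\mu,\delta),\qquad s\in J.
\]
By this, Lemma \ref{broad}, and \eqref{E2}, each generation contributes at most
\[
C\delta^{-\epsilon}\int_I\cE_q(\pi_s^{d-1}\mu,\delta^d)\,ds.
\]
Now \eqref{FI} follows from \eqref{J0} at the scale $\delta^d$.

To prove the lemma we need the following inequality.

\begin{thm}[Serre \cite{Se}]\label{serre}
Let $\bA$ be a bounded, compactly supported field of positive semidefinite symmetric
$d\times d$ matrices on $\R^d$. If its row-wise divergence is a finite measure, then
\[
\int(\det\bA)^{\frac1{d-1}}\le C_d\|\Div\bA\|^{\frac d{d-1}}.
\]
\end{thm}

\begin{proof}[Proof of Lemma \ref{broad}]
Let $\nu=\mu\times\phi_\delta(y)dy$. For $\zeta=(z,y)$, put
$\Gamma_\zeta(s)=\Gamma(z,s)+y$ and $P_\zeta=\xi\cdot\Gamma_\zeta$. Then $F_J$ is the
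density of the image of $ds|_J\times\nu$ under $(s,\zeta)\mapsto\Gamma_\zeta(s)$. Let
$s_J$ be the left endpoint of $J$, and set
\[
Ty=\big(\ell^{j-d}\xi^{(j)}(s_J)\cdot y\big)_{j=0}^{d-1},\qquad
\widetilde\Gamma_\zeta(u)=T\Gamma_\zeta(s_J+\ell u),\quad u\in[0,1].
\]
We have $\widetilde\Gamma_\zeta'(u)=a(z,s_J+\ell u)\widetilde v(u)$. By \eqref{dual}
and Taylor's theorem, the components of $\widetilde v$ satisfy
\[
\widetilde v_j(u)=\frac{(-1)^ju^{d-1-j}}{(d-1-j)!}+O(\ell)\quad\text{in }C^1([0,1]).
\]
Hence $|\widetilde\Gamma_\zeta'|+|\widetilde\Gamma_\zeta''|\lesssim1$. If $\ell$ is
small and $u_1,\dots,u_d$ are $1/K$-separated, then
\begin{equation}\label{trans}
\big|\det\big(\widetilde\Gamma_{\zeta_1}'(u_1),\dots,
\widetilde\Gamma_{\zeta_d}'(u_d)\big)\big|\gtrsim1
\quad\text{for all }\zeta_1,\dots,\zeta_d.
\end{equation}
Define the rescaled density $\widetilde F_J$ by
$F_J(y)=\ell|\det T|\widetilde F_J(Ty)$, and define $\widetilde F_{J'}$ with the same
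$\ell$ and $T$.

Tile $\R^d$ by unit cubes $Q$. Let $\nu_Q$ be the restriction of $\nu$ to
$\{\zeta:\widetilde\Gamma_\zeta(0)\in CQ\}$, with $C$ so large that this set contains
all the curves which meet $Q$. Define $\bA$ by
\[
\int\bA\,\varphi=\int\!\!\int_0^1\varphi(\widetilde\Gamma_\zeta(u))\,
\widetilde\Gamma_\zeta'(u)\otimes\widetilde\Gamma_\zeta'(u)\,du\,d\nu_Q(\zeta).
\]
It is bounded, since $|\bA|\lesssim\widetilde F_J$. Integration by parts in $u$ gives
$\|\Div\bA\|\lesssim\|\nu_Q\|$.

Disintegrating, we write $\bA(y)=\int w\otimes w\,dm_y(w,u)$, where
$w=\widetilde\Gamma_\zeta'(u)$. For almost every $y\in Q$, the measure $m_y$ gives
mass $\widetilde F_{J'}(y)$ to the set where $s_J+\ell u\in J'$. The Cauchy--Binet
formula reads
\[
\det\bA(y)=\frac1{d!}\int\det(w_1,\dots,w_d)^2\,dm_y^{\otimes d}.
\]
If $y\in TG_J$, there are $d$ pairwise nonadjacent children with
$\widetilde F_{J'}(y)\ge\widetilde F_J(y)/2K$. So \eqref{trans} gives
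$\det\bA\gtrsim\widetilde F_J^d$ on $Q\cap TG_J$. By Theorem \ref{serre} and
H\"older's inequality, $\int_{Q\cap TG_J}\widetilde F_J^q\lesssim\|\nu_Q\|^q$. Summing
over $Q$, we get
\[
\int_{TG_J}\widetilde F_J^q\lesssim\int\nu\big\{\zeta':
|\widetilde\Gamma_{\zeta'}(0)-\widetilde\Gamma_\zeta(0)|\le1\big\}^{q-1}d\nu(\zeta).
\]

For such a pair, $h=P_{\zeta'}-P_\zeta$ satisfies $|h^{(j)}(s_J)|\le\ell^{d-j}$ for
$j<d$, and $|h^{(d)}|\lesssim1$. Hence, for every $s\in J$,
\[
\pi_s^{d-1}h\in\cB:=\prod_{j=0}^{d-2}[-C\ell^{d-j},C\ell^{d-j}].
\]
The image of $\nu$ under $\zeta\mapsto\pi_s^{d-1}P_\zeta$ is the convolution of
$\pi_s^{d-1}\mu$ with a probability measure. Since $\ell|\det T||\cB|\sim1$,
\eqref{E1} and \eqref{E2} give
\[
\int_{G_J}F_J^q=\ell^q|\det T|^{q-1}\int_{TG_J}\widetilde F_J^q
\lesssim\ell\,\cE_q(\pi_s^{d-1}\mu,\cB)\lesssim\ell\,\cE_q(\pi_s^{d-1}\mu,\ell^d).
\]
Averaging over $s\in J$ completes the proof.
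\end{proof}

\subsection{Sharpness of Theorem \ref{main}}\label{sec:sharp}
Let $l=m$, and choose $z_0$ and an interval on which $\psi(z_0,\cdot)>0$. The $N$
functions $\partial_{z_i}P_{z_0}$ have nonvanishing Wronskian, so they are linearly
independent on every subinterval. Functions whose Wronskian vanishes identically are
dependent on some subinterval. Hence the Wronskian of the $m$ functions
$\partial_{t_i}P_{z_0}$ is nonzero at some $s_0$ with $\psi(z_0,s_0)>0$. By the
implicit function theorem, the equation
\[
\pi_{s_0}^mP_{(x,t)}=\pi_{s_0}^mP_{z_0}
\]
defines $z(x)=(x,t(x))$ for $x$ in a small closed ball $X$. We claim that, for small
$\ell$,
\begin{equation}\label{El}
E_\ell=\{\Gamma(z(x),s):x\in X,\ |s-s_0|\le\ell\}\quad\text{satisfies}\quad
|E_\ell|\lesssim\ell^{p_0}.
\end{equation}

Divide $X$ into $O(\ell^{-d(d-1)/2})$ sets on each of which $P_{z(x)}^{(j)}(s_0)$
varies by at most $\ell^{N-1-j}$ for $m\le j<N$. Divide $[s_0-\ell,s_0+\ell]$ into
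$O(\ell^{1-m})$ intervals $[s_1,s_1+\ell^m]$. If $x,x'$ lie in the same set, Taylor's
theorem and \eqref{Pj} give
\[
\big|\xi^{(j)}(s_1)\cdot\big(\Gamma(z(x),s_1)-\Gamma(z(x'),s_1)\big)\big|
\lesssim\ell^{N-1-j},\qquad j<d.
\]
For $s\in[s_1,s_1+\ell^m]$, \eqref{parallel} and \eqref{dual} give
\[
\big|\xi^{(j)}(s_1)\cdot\big(\Gamma(z(x),s)-\Gamma(z(x),s_1)\big)\big|
\lesssim\ell^{m(d-j)}\le\ell^{N-1-j}.
\]
So each set and each interval together contribute a volume
$O(\ell^{md+d(d-1)/2})$, and \eqref{El} follows.

Take continuous $0\le f_j\le1$, equal to $1$ on $E_{2^{-j}}$ and supported in a set of
measure $O(2^{-jp_0})$. For a large fixed $j_0$, let $f=\sum_{j_0<j\le j_0+L}2^jf_j$.
Then $\cM f\gtrsim L$ on $X$. On the other hand, $\|f\|_{p}^{p}\lesssim L$ for
$p\le p_0$, and $\|f\|_1\lesssim1$. Letting $L\to\infty$ disproves \eqref{Mf} for
$1\le p\le p_0$.

\section{Induction on intervals}\label{sec:jets}

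In this section we prove Theorem \ref{jets}, assuming the polynomial case below.
After an affine change of variable, $I=[0,1]$. Let $\cP$ be the space of real
polynomials of degree less than $N$, with the norm $|\pi_0^NP|$.

\begin{prop}\label{poly}
Let $1\le n<N$, $q=1+1/(n(N-n))$, and $0<\rho\le1/2$. Let $\nu$ be a measure on the
unit ball of $\cP$ which gives mass at most $Au^n$ to every ball of radius
$u\ge\rho$. Then
\[
\int_0^1\cE_q(\pi_s^n\nu,\rho)\,ds\lesssim\rho^{-\epsilon}A^{q-1}\|\nu\|.
\]
\end{prop}

\subsection{The case $\alpha=n$}
For an interval $J\subset I$ of length $\ell$, set
\[
\|h\|_J=\max_{j<N}\,\ell^j\sup_J|h^{(j)}|,\qquad
\bB_J(P,r)=\{Q\in\cF:\|Q-P\|_J\le r\},
\]
and, for a measure $\nu$ on $\cF$,
\[
[\nu]_J=\ell^{\frac{n(n-1)}2}\sup_{P\in\cF,\ r\ge\delta^n}r^{-n}\nu(\bB_J(P,r)).
\]
Let $s_J$ be the left endpoint of $J$. If $h\in\cF-\cF$, the rescaled function
$\widetilde h(u)=h(s_J+\ell u)$, $u\in[0,1]$, satisfies
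\begin{equation}\label{flat}
\|\widetilde h\|=\|h\|_J,\qquad|\widetilde h^{(N)}(u)|\le B\ell\,|\pi_u^N\widetilde h|.
\end{equation}
Thus \eqref{gron} holds for $\widetilde h$, uniformly in $J$. In particular,
$(\cF,\|\cdot\|_J)$ is uniformly bi-Lipschitz to a subset of $\R^N$. If $J'\subset J$
has length $\ell/K$, then for a constant $C_0\ge1$,
\begin{equation}\label{crude}
\|h\|_J\le C_0K^{N-1}\|h\|_{J'},\qquad[\nu]_{J'}\lesssim K^{n(N-1)}[\nu]_J.
\end{equation}
The next proposition says that the loss in the second inequality almost disappears on
average over $J'$.

\begin{prop}\label{onestep}
Let $2\le K\le1/\delta$ be an integer. Suppose $B|J|\le K^{1-N}$ and $[\nu]_J\le A$.
Divide $J$ into $K$ equal intervals $J'$. Then for each $J'$ there is a decomposition
$\nu=\sum_{0\le i\le C\log(1/\delta)}\nu_{J',i}$ such that
$[\nu_{J',i}]_{J'}\lesssim2^iA$ and
\[
\frac1K\sum_{J'}\sum_i2^{i(q-1)}\|\nu_{J',i}\|\lesssim K^\epsilon\log(1/\delta)\|\nu\|.
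\]
\end{prop}

Assuming this, we prove Theorem \ref{jets} with $\alpha=n$. Fix an integer
$L\ge N^3/\epsilon$ with $L>N$, and let $K=\lceil\delta^{-1/L}\rceil$. We may assume
$\delta$ is so small that $B\le K\le1/\delta$, since otherwise the estimate is
trivial. The intervals of generation $k$ are those obtained by dividing $I$ into $K^k$
equal parts.

For $J$ of generation $N$, \eqref{crude} gives $[\mu]_J\lesssim K^{N^3}A$. From this
generation on, $B|J|\le K^{1-N}$. So we may apply Proposition \ref{onestep}
repeatedly, to all the pieces, until generation $L$. For each $J$ of generation $L$ we
obtain a decomposition $\mu=\sum_\iota\mu_{J,\iota}$ into $O((\log1/\delta)^L)$ terms,
and numbers $A_{J,\iota}\ge[\mu_{J,\iota}]_J$, such that
\begin{equation}\label{iterated}
\sum_J|J|\sum_\iota A_{J,\iota}^{q-1}\|\mu_{J,\iota}\|
\lesssim K^{N^3}\big(K^\epsilon\log(1/\delta)\big)^LA^{q-1}\|\mu\|
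\lesssim\delta^{-3\epsilon}A^{q-1}\|\mu\|.
\end{equation}

Now $\ell=|J|\sim\delta$. Fix $s\in J$ and $y\in\R^n$. A difference $h$ of two members
of $\{Q:|\pi_s^nQ-y|\le\delta\}$ satisfies
\[
\ell^j|h^{(j)}(s)|\lesssim\delta^{j+1}\quad(j<n),\qquad
\ell^j|h^{(j)}(s)|\lesssim\delta^n\quad(n\le j<N).
\]
So this set is covered by $O(\prod_{j<n}\delta^{j+1-n})$ balls $\bB_J(P,C\delta^n)$.
Its $\mu_{J,\iota}$-measure is therefore
\[
\lesssim\Big(\prod_{j<n}\delta^{j+1-n}\Big)\delta^{n^2}\ell^{-\frac{n(n-1)}2}A_{J,\iota}
\sim\delta^nA_{J,\iota}.
\]
Hence
$\cE_q(\pi_s^n\mu_{J,\iota},\delta)\lesssim A_{J,\iota}^{q-1}\|\mu_{J,\iota}\|$. We sum
in $\iota$ using subadditivity of $\cE_q^{1/q}$ and H\"older's inequality, and then
integrate in $s$. By \eqref{iterated} this gives the desired bound with
$\delta^{-4\epsilon}$.

\subsection{Proof of Proposition \ref{onestep}}
Let $\ell=|J|$ and $A_0=\ell^{-n(n-1)/2}A$, so that $\nu(\bB_J(P,r))\le A_0r^n$ for
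$r\ge\delta^n$. Define
\[
D_{J'}(P,r)=\frac{\nu(\bB_{J'}(P,r))}{K^{n(n-1)/2}A_0\,r^n}.
\]
We claim that, for each $r\ge\delta^n$,
\begin{equation}\label{claim}
\frac1K\sum_{J'}\int D_{J'}(P,r)^{q-1}\,d\nu(P)\lesssim K^\epsilon\|\nu\|.
\end{equation}

The proposition follows from this. Let $D_{J'}(P)$ be the supremum of $D_{J'}(P,r)$
over $r=2^k\delta^n$, $k\ge0$. Since $\cF$ has diameter at most $B$, only
$O(\log1/\delta)$ values of $r$ matter. So $D_{J'}(P)$ satisfies \eqref{claim} with an
additional factor $\log(1/\delta)$. Also, $D_{J'}\lesssim K^{n(N-1)}$ by
\eqref{crude}. Let $\nu_{J',0}$ be the restriction of $\nu$ to $\{D_{J'}\le1\}$, and
let $\nu_{J',i}$, $i\ge1$, be its restriction to $\{2^{i-1}<D_{J'}\le2^i\}$. A ball
which meets one of these sets lies in a ball of twice the radius centered in that set.
Therefore $[\nu_{J',i}]_{J'}\lesssim2^iA$, as required.

It remains to prove \eqref{claim}. Put $\rho=K^{1-N}$ and $R=C_0r/\rho$. By
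\eqref{crude}, $\bB_{J'}(P,r)\subset\bB_J(P,R)$. Choose a maximal $R$-separated set
$\{P_b\}$ in $(\cF,\|\cdot\|_J)$. The balls $\bB_J(P_b,R)$ cover $\cF$, and the balls
$U_b=\bB_J(P_b,2R)$ have bounded overlap.

For $Q\in U_b$, let $Q^\flat\in\cP$ be the Taylor polynomial at $0$ of
$(\widetilde Q-\widetilde P_b)/2R$. It lies in the unit ball of $\cP$. Let $\nu_b$ be
the image of $\nu|_{U_b}$ under $Q\mapsto Q^\flat$. For $P,Q\in U_b$, the polynomial
$Q^\flat-P^\flat$ is the Taylor polynomial of $h=(\widetilde Q-\widetilde P)/2R$, and
$\|h\|\le2$. By \eqref{flat} and $B\ell\le\rho$,
\begin{equation}\label{taylor}
|\pi_0^N(Q^\flat-P^\flat)|\sim\|h\|,\qquad
\sup_{u\in[0,1]}\big|\pi_u^N\big(h-(Q^\flat-P^\flat)\big)\big|\le2\rho.
\end{equation}
The first relation and $R\rho\ge\delta^n$ show that $\nu_b$ satisfies the hypothesis
of Proposition \ref{poly} with the constant $CA_0R^n$.

Let $P\in\bB_J(P_b,R)$, $Q\in\bB_{J'}(P,r)$, and $s_J+\ell u\in J'$. Then $Q\in U_b$
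and $|h^{(j)}(u)|\le K^jr/2R\le K^j\rho$. By \eqref{taylor},
\[
\pi_u^n(Q^\flat-P^\flat)\in\cB:=\prod_{j=0}^{n-1}[-3K^j\rho,3K^j\rho].
\]
Since $R^n|\cB|\sim K^{n(n-1)/2}r^n$, we get
\[
D_{J'}(P,r)\lesssim\frac1{A_0R^n}\cdot\frac{\pi_u^n\nu_b(\pi_u^nP^\flat+\cB)}{|\cB|}.
\]
Raise this to the power $q-1$ and integrate in $P$ and $u$. By \eqref{E1}, \eqref{E2},
and Proposition \ref{poly},
\begin{align*}
\frac1K\sum_{J'}\int_{\bB_J(P_b,R)}D_{J'}(P,r)^{q-1}d\nu(P)
&\lesssim(A_0R^n)^{1-q}\int_0^1\cE_q(\pi_u^n\nu_b,\rho)\,du\\
&\lesssim\rho^{-\epsilon/N}\nu(U_b).
\end{align*}
Summation over $b$ gives \eqref{claim}.\qed

\subsection{The case $\alpha=n+1$}
We cut $\cF$ into families of type $(N-1,C)$ by a discrete form of Marstrand's slicing
argument. We may assume $A=1$. It suffices to bound the integral over
$J=[s_0,s_0+c]$ for a small constant $c=c(N,B)$. Put $\delta_1=\delta^n$. Moving the
mass of $\mu$ by at most $\delta_1$, we may replace $\cF$ by a finite
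$\delta_1$-separated subset. Then $\mu(\bB(P,r))\lesssim r^{n+1}$ for $r\ge\delta_1$.

For $\omega$ uniformly distributed in $[-1,1]^{N-1}$, set
\[
L_\omega P=P^{(N-1)}(s_0)+\omega\cdot\pi_{s_0}^{N-1}P,\qquad
S_k=\{P\in\cF:k\le L_\omega P/(c\delta_1)<k+1\}.
\]
There are $O(1/\delta_1)$ nonempty sets $S_k$. Let $h\ne0$ be a difference of two
members of $S_k$, and let $s\in J$. By \eqref{gron} and $\delta_1\le\|h\|$,
\[
\|h\|\lesssim|\pi_{s_0}^{N-1}h|+c\delta_1\lesssim|\pi_s^{N-1}h|+c\|h\|.
\]
Taking $c$ small gives $\|h\|\lesssim|\pi_s^{N-1}h|$. So $S_k$ is of type $(N-1,C)$ on
$J$, and the corresponding metric is comparable to the original one.

For any nonzero $h\in\cF-\cF$, the probability that $|L_\omega h|\le\delta_1$ is
$O(\delta_1/\|h\|)$. Indeed, if $|\pi_{s_0}^{N-1}h|\ge|h^{(N-1)}(s_0)|/2N$, we
integrate in a suitable coordinate of $\omega$. Otherwise
$|L_\omega h|\gtrsim\|h\|$ for all $\omega$. Let $S(P)$ be the set $S_k$ containing
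$P$. Summing over dyadic distances $u$, we get
\[
\mathbb E\,\mu\big(S(P)\cap\bB(P,r)\big)\lesssim
\sum_{\delta_1\le u\le2r}u^{n+1}\frac{\delta_1}u\lesssim\delta_1r^n,\qquad r\ge\delta_1.
\]
Thus
\[
D(P)=\sup_{r=2^j\delta_1,\ j\ge0}\delta_1^{-1}r^{-n}\mu\big(S(P)\cap\bB(P,r)\big)
\]
satisfies $\mathbb E\,D(P)\lesssim\log(1/\delta)$ and $D\lesssim1/\delta_1$. Fix
$\omega$ with $\int D\,d\mu\lesssim\log(1/\delta)\|\mu\|$.

Decompose $\mu=\sum_i\mu^i$ by restricting to $\{D\le1\}$ and
$\{2^{i-1}<D\le2^i\}$. There are $O(\log1/\delta)$ terms. The measure
$\mu^i_k=\delta_1^{-1}\mu^i|_{S_k}$ satisfies the hypothesis of the case $\alpha=n$,
with $N-1$ in place of $N$ and $A\lesssim2^i$. The exponent in that case is the present
$q$. Since $\mu^i=\delta_1\sum_k\mu_k^i$, subadditivity and H\"older's inequality give
\[
\int_J\cE_q(\pi_s^n\mu^i,\delta)\,ds\lesssim
\delta_1\sum_k\int_J\cE_q(\pi_s^n\mu_k^i,\delta)\,ds
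\lesssim\delta^{-\epsilon}2^{i(q-1)}\|\mu^i\|.
\]
Finally, $\sum_i2^{i(q-1)}\|\mu^i\|\lesssim\int(1+D)\,d\mu$ because $q\le2$. Summing
in $i$ completes the proof of Theorem \ref{jets}.

\section{The polynomial case}\label{sec:poly}

We prove Proposition \ref{poly} using the following two results. The first is
\cite[Corollary 9.1]{OA}, which we quote from \cite[(4.1)]{HJ1}. Let
$\mathcal K_\rho g(\omega)$ be the supremum of the averages of $|g|$ over the tubes of
length $1$ and radius $\rho$ parallel to $\omega$.

\begin{thm}[Kakeya maximal theorem]\label{kakeya}
For $D\ge2$ and $0<\rho\le1$,
\[
\|\mathcal K_\rho g\|_{L^D(\mathbb S^{D-1})}\le
C_D\big(\log(2/\rho)\big)^{2(D-1)/D}\|g\|_{L^D(\R^D)}.
\]
\end{thm}

\begin{thm}[Gan--Guo--Wang \cite{GGW}]\label{ggw}
Let $\Lambda$ be a smooth nondegenerate curve in $\R^N$, let $n\le N$, and let $\Pi_s$
be the orthogonal projection onto the span of $\Lambda'(s),\dots,\Lambda^{(n)}(s)$.
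For every bounded Borel set $Z\subset\R^N$,
$\dim_H\Pi_sZ=\min(n,\dim_HZ)$ for almost every $s$.
\end{thm}

Identify $\cP$ with $\R^N$ via $\pi_0^N$, and take
$\Lambda'(s)=(s^j/j!)_{j=0}^{N-1}$. Then $\pi_s^n$ and $\Pi_s$ differ by a linear
isomorphism, so Theorem \ref{ggw} holds for $\pi_s^n$.

\subsection{Finding one large projection}

\begin{lem}\label{oneproj}
Let $\nu$ be as in Proposition \ref{poly} with $A=1$, and suppose $\nu$ is carried by
a subset $\cZ$ of the unit ball. Then there is $s_0\in[2,3]$ such that
\[
\big|\pi_{s_0}^n\cZ+[-\rho,\rho]^n\big|\gtrsim\rho^\epsilon\|\nu\|.
\]
\end{lem}

\begin{proof}
We may assume $0<\|\nu\|\le1$. The claim is trivial if $\rho$ is bounded below. So
suppose $\rho$ is small in terms of $\epsilon$, and that the left side is at most
$\rho^\epsilon\|\nu\|$ for every $s_0\in[2,3]$. We derive a contradiction.

Let $M=\lceil1/\|\nu\|\rceil$, and let $h_1,\dots,h_M$ be independent and uniformly
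distributed in the unit ball. For a ball $Q$ of radius $u\in[\rho,1]$, the variables
$u^{-n}\nu(Q-h_j)$ lie in $[0,1]$, and their expectations add up to at most $2$. So
their sum exceeds $\tau$ with probability at most $e^{4-\tau}$. Only $O(\rho^{-N})$
balls need be tested. Hence, for some choice of the $h_j$, the normalized sum
$\bar\nu$ of the translates of $\nu$ is a probability measure on the ball of radius
$2$ with
\[
\bar\nu(Q)\le C\log(1/\rho)\,u^n\quad\text{for all balls $Q$ of radius }u\ge\rho.
\]
For each $s\in[2,3]$, the image under $\pi_s^n$ of its support is covered by
$C\rho^{\epsilon-n}$ cubes of side $\rho$.

Let $X_0,X_1,\dots$ be independent with law $\bar\nu$, and let $Z$ be the support of
the law of $X=\sum_j\rho^jX_j$. If $X$ lies in a given ball of radius $\rho^i$, then
each $X_j$, $j<i$, lies in a ball of radius $5\rho$ determined by
$X_0,\dots,X_{j-1}$. This has probability at most $(C\rho^n\log(1/\rho))^i$. By the
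mass distribution principle, $\dim_HZ>n-\epsilon/2$ when $\rho$ is small.

On the other hand, for every $s\in[2,3]$ the set $\pi_s^nZ$ is covered by
$(C\rho^{\epsilon-n})^i$ cubes of side $O(\rho^i)$. So $\dim_H\pi_s^nZ<n-\epsilon/2$.
This contradicts Theorem \ref{ggw}.
\end{proof}

\subsection{Proof of Proposition \ref{poly}}
We may assume $A=1$. Let $k=N-n$ and $p=q'=nk+1$. We first choose coordinates in which
every component of the jet has degree at most $k$. For $P\in\cP$, put
$\mathbf P(s,w)=w^{N-1}P(s/w)$ and
\[
Y_P(s)=\big(\partial_s^i\partial_w^{n-1-i}\mathbf P(s,1)\big)_{i=0}^{n-1}.
\]
This is a polynomial curve of degree at most $k$. By Euler's identity its $i$-th
component is
\[
(k+1-s\partial_s)\cdots(N-1-i-s\partial_s)P^{(i)},
\]
the product being empty when $i=n-1$. So $Y_P(s)$ is obtained from $\pi_s^nP$ by a
triangular matrix with polynomial entries and nonzero constant diagonal. We may
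therefore replace $\pi_s^nP$ by $Y_P(s)$, both in the proposition and in Lemma
\ref{oneproj}.

For $g\ge0$ on $[0,1]\times\R^n$, let $g_\rho(s,y)$ be the average of $g(s,\cdot)$
over $y+[-\rho,\rho]^n$, and set
\[
G(P)=\int_0^1g_\rho(s,Y_P(s))\,ds.
\]
It suffices to prove
\begin{equation}\label{weak}
\tau^p\,\nu\{G>\tau\}\lesssim\rho^{-2\epsilon}\|g\|_p^p,\qquad\tau>0.
\end{equation}
Indeed, this gives
$\int G\,d\nu\lesssim\rho^{-2\epsilon/p}\|g\|_p\|\nu\|^{1/q}$, which is the dual form
of the proposition.

Let $\cZ$ be the part of the unit ball where $G>\tau$. By Lemma \ref{oneproj} applied
to $\nu|_\cZ$, there is $s_0\in[2,3]$ such that
\[
W=\{Y_P(s_0):P\in\cZ\}+[-\rho,\rho]^n\quad\text{satisfies}\quad
|W|\gtrsim\rho^\epsilon\nu(\cZ).
\]
Set $s(u)=s_0-1/u$. The interval $I_0=\{u:s(u)\in[0,1]\}$ lies in $[1/3,1]$. For
$\mathbf y=(y_1,\dots,y_k)\in\R^{nk}$, define
\[
\widetilde g(\mathbf y,u)=g_{C\rho}\Big(s(u),\ u^{-k}\sum_{i=1}^ku^{i-1}y_i\Big)
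\]
if $|\mathbf y|\le C$ and $u\in I_0$, and let $\widetilde g=0$ otherwise. Here $C$ is
a large constant. Integrating first in $y_1$, we see that
$\|\widetilde g\|_{L^p(\R^{nk+1})}\lesssim\|g\|_p$.

Let $w\in W$. Choose $P\in\cZ$ with $|w-Y_P(s_0)|\le\rho$, and put
$Y=Y_P+w-Y_P(s_0)$. Then
\[
u^kY(s(u))=b_0+b_1u+\dots+b_ku^k,\qquad b_k=w,\quad|b_i|\lesssim1.
\]
Take any $r_1,\dots,r_{k-1}\in[-1,1]^n$, and set $r_0=0$ and $r_k=w$. Following
\cite{Na,HJ1}, consider the line
\[
y_i(u)=b_{i-1}-r_{i-1}+ur_i,\qquad1\le i\le k.
\]
The sum $\sum_iu^{i-1}y_i(u)$ telescopes to $u^kY(s(u))$. Since $|Y-Y_P|\le\rho$, it
follows that
\[
\widetilde g(\mathbf y,u)\gtrsim g_\rho\big(s(u),Y_P(s(u))\big)
\quad\text{if }u\in I_0\text{ and }|\mathbf y-\mathbf y(u)|\le\rho.
\]
The integral of $\widetilde g$ over this region is $\gtrsim\rho^{nk}\tau$, and the
region is covered by $O(1)$ unit tubes of radius $\rho$ parallel to
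$(r_1,\dots,r_{k-1},w,1)$. So $\mathcal K_\rho\widetilde g\gtrsim\tau$ in this
direction.

As the $r_i$ and $w$ vary, these directions fill a set of measure $\gtrsim|W|$ in
$\mathbb S^{nk}$. Theorem \ref{kakeya} with $D=nk+1=p$ gives
$\tau^p|W|\lesssim\rho^{-\epsilon}\|g\|_p^p$. This proves \eqref{weak}.\qed

\begin{thebibliography}{99}

\bibitem{BGHS} D. Beltran, S. Guo, J. Hickman, A. Seeger, \emph{Sharp $L^p$ bounds for
the helical maximal function}, arXiv:2102.08272.

\bibitem{BH} D. Beltran, J. Hickman, \emph{A counterexample for local smoothing for
averages over curves}, preprint, 2025.

\bibitem{B} J. Bourgain, \emph{Averages in the plane over convex curves and maximal
operators}, J. Analyse Math. 47 (1986), 69--85.

\bibitem{BG} J. Bourgain, L. Guth, \emph{Bounds on oscillatory integral operators based
on multilinear estimates}, Geom. Funct. Anal. 21 (2011), 1239--1295.

\bibitem{CCGSYZ} A. Chang, M. Chen, S. Guo, M. Shen, T. Yang, J. Zahl, \emph{On planar
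Nikodym-type sets}, arXiv:2609.39217.

\bibitem{GGW} S. Gan, S. Guo, H. Wang, \emph{A restricted projection problem for
fractal sets in $\R^n$}, Camb. J. Math. 12 (2024).

\bibitem{GMO} S. Gan, D. Maldague, C. Oh, \emph{Sharp local smoothing estimates for
curve averages}, arXiv:2507.09696.

\bibitem{GOS} S. Gan, C. Oh, J. Shin, \emph{Sharp helical maximal estimates in all
dimensions}, arXiv:2610.37250.

\bibitem{HJ1} Y. He, C. Jian, \emph{Curved Kakeya and Nikod\'ym sets under Bourgain's
condition}, arXiv:2612.20861.

\bibitem{HJ2} Y. He, C. Jian, \emph{Endpoint curved Kakeya--Brascamp--Lieb inequalities
and low regularity}, arXiv:2612.20799.

\bibitem{KLO1} H. Ko, S. Lee, S. Oh, \emph{Maximal estimates for averages over space
curves}, Invent. Math. 228 (2022).

\bibitem{KLO2} H. Ko, S. Lee, S. Oh, \emph{Sharp smoothing properties of averages over
curves}, Forum Math. Pi 11 (2023).

\bibitem{LLO} J. Lee, S. Lee, S. Oh, \emph{The elliptic maximal function}, J. Funct.
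Anal. 288 (2025).

\bibitem{LM} E. Lindenstrauss, A. Mohammadi, \emph{Polynomial effective density in
quotients of $\mathbb H^3$ and $\mathbb H^2\times\mathbb H^2$}, Invent. Math. 231
(2023).

\bibitem{Na} A. Nadjimzadah, \emph{Lifting curved Kakeya sets to linear Kakeya sets},
arXiv:2609.06299.

\bibitem{OW} C. Oh, J. Woo, \emph{Improved $L^p$ bounds for the helical maximal
function in dimensions $n\ge5$}, arXiv:2609.17466.

\bibitem{OA} OpenAI, \emph{Local smoothing for the Euclidean wave equation},
manuscript, 25 October 2026.

\bibitem{PS} M. Pramanik, A. Seeger, \emph{$L^p$ regularity of averages over curves and
bounds for associated maximal operators}, Amer. J. Math. 129 (2007), 61--103.

\bibitem{Se} D. Serre, \emph{Divergence-free positive symmetric tensors and fluid
dynamics}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 35 (2018), 1209--1234.

\bibitem{W} T. Wolff, \emph{A Kakeya-type problem for circles}, Amer. J. Math. 119
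(1997), 985--1026.

\bibitem{Z} J. Zahl, \emph{On maximal functions associated to families of curves in the
plane}, arXiv:2307.05894.

\end{thebibliography}

\end{document}
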